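\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hil}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\re}{Re}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemm}[Prop]{Lemma}
\newtheorem{Theo}[Prop]{Theorem}
\newtheorem{Coro}[Prop]{Corollary}
\newtheorem{Defi}[Prop]{Definition}

\begin{document}

\title{A sharp threshold for the autocovariance to force a stationary process to be Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask when the autocovariance of an ergodic stationary process implies, by itself, that the process is Gaussian. The threshold is square summability. For every $r>2$, a generic autocovariance in $\ell^r$, in the sense of Baire, is the autocovariance of no ergodic process other than a Gaussian one. The same holds for a generic autocovariance of order $o(|t|^{-\beta})$, for every $0\le\beta<1/2$. No moment beyond the second is assumed. In contrast, every nonzero autocovariance in $\ell^2$ belongs to ergodic non-Gaussian processes, which can be chosen with Gaussian marginals of any fixed order. The proof uses random sets of frequencies to show that the spectral representation of the process is a martingale in the frequency variable.
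\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification: 60G10, 60G15, 37A30, 62M15, 43A46.}

\section{Introduction}\label{intro}

A statistician who observes a stretch $X_1,\ldots,X_n$ of a stationary process $\mathbf X=(X_t)_{t\in\Z}$ usually begins by estimating its mean and its autocovariance $\gamma$. If $\mathbf X$ is Gaussian, nothing else remains to be estimated. It is therefore natural to ask how much more of the distribution has to be examined before Gaussianity can be asserted.

The tests of Epps \cite{Epps} and of Lobato and Velasco \cite{LV} examine the one-dimensional marginal. Cuesta-Albertos, Gamboa and Nieto-Reyes \cite{CGN} point out that a marginal of fixed order is not enough, and they illustrate this with a non-Gaussian sequence of pairwise independent Gaussian variables. Their remedy, based on \cite{CBFM}, is to examine a random linear combination of the whole past.

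How much has to be examined depends, however, on $\gamma$. Foia\c{s} and Str\u{a}til\u{a} \cite{FS} proved that an ergodic process is necessarily Gaussian if its spectral measure has no atoms and is concentrated on $K\cup(-K)$, where $K$ is a Kronecker set. This means that every continuous unimodular function on $K$ is a uniform limit of characters. For such an autocovariance there is no ergodic non-Gaussian alternative at all. The phenomenon was studied in \cite{LPT}, and Parreau \cite{Par} extended it to independent Helson sets. He also treated arbitrary independent sets, for processes satisfying Carleman's moment condition.

The Kronecker and Helson examples are remote from time series analysis, since their autocovariances do not even tend to zero. Thouvenot asked whether decay to zero is compatible with the phenomenon (see \cite{KL}). Decay at a power rate meets a further obstacle, because it rules out the independence of $K$ on which all these results rest. Indeed, if $0\ne\gamma\in\ell^r$ with $r<\infty$, a convolution power of the spectral measure has a density. By Steinhaus' theorem, $K$ then generates the whole circle, whereas an independent set generates a torsion-free group.

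In this paper we show that the phenomenon nevertheless persists, and is the typical behavior, all the way to square summability. Theorem \ref{main} states the following.
\begin{itemize}
\item Let $2<r<\infty$. For every $\gamma$ in a dense $G_\delta$ subset of the autocovariances in $\ell^r$, every ergodic process with autocovariance $\gamma$ is Gaussian. The same is true among the autocovariances with $\gamma(t)=o(|t|^{-\beta})$, for each $0\le\beta<1/2$.
\item If $r\le2$ or $\beta>1/2$, no nonzero autocovariance has this property.
\end{itemize}
The second statement is elementary and shows that the exponents in the first are optimal. The first contains a positive answer to Thouvenot's question, but its point is the rate. For example, given $m$ and $\epsilon>0$, there is an autocovariance with
\[
\gamma(0)=1,\qquad \gamma(1)=\cdots=\gamma(m)=0,\qquad |\gamma(t)|\le\epsilon |t|^{-0.49}\quad(t\neq0),
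\]
such that every ergodic process having it is Gaussian.

As in \cite{FS} and \cite{Par}, we study the process obtained by cutting the spectrum at a variable frequency, and, as in \cite{Par}, one step is to gain integrability. We obtain it from Bourgain's theorem on $\Lambda(p)$ sets \cite{Bou}, which was used to construct fractal measures in \cite{LW}. This gives only slightly more than two moments, so the method of moments is not available. In its place we use a counting argument. A function of the low frequencies has too few degrees of freedom to put its energy on a substantial part of an independent random set of high frequencies. From this we deduce that the high frequencies have conditional mean zero given the low ones, and the martingale central limit theorem concludes. The combination of Baire's theorem with a random choice of frequencies follows K\"orner's method for constructing singular measures (see, for example, \cite{Kor}).

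Section \ref{nota} fixes the notation. Section \ref{prelim} collects the known results that we need and treats the square summable case. The main theorem is proved in Section \ref{force}. Section \ref{cons} gives some consequences, including a consistent test that uses only the sample autocovariances, and Section \ref{disc} discusses what remains open.

\section{Notations and basic definitions}\label{nota}

Let $\T=\R/\Z$ and $e(x)=\exp(2\pi ix)$. For $x\in\T$, $|x|$ is the distance from $x$ to $0$. Processes are real valued unless otherwise stated, and stationary means strictly stationary. An \emph{autocovariance} is a sequence $\gamma(t)=\int_\T e(t\lambda)\,d\sigma(\lambda)$, where the \emph{spectral measure} $\sigma$ is finite, positive and symmetric. If $\gamma(t)\to0$, then $\sigma$ has no atoms, by Wiener's lemma.

An \emph{ergodic system} is a probability space with an invertible, measure preserving, ergodic map $T$. We write $Uf=f\circ T$. Each complex $f\in L^2$ has a spectral measure $\sigma_f$, defined by $\E[U^tf\cdot\bar f]=\int e(t\lambda)\,d\sigma_f$. If $u$ is a bounded Borel function on $\T$, then $u(U)f$ has spectral measure $|u|^2\sigma_f$. We put $\Pi_B=1_B(U)$ and recall that $\overline{\Pi_Bf}=\Pi_{-B}\bar f$. For these facts, and for the standard properties of Gaussian systems, see \cite{CFS}.

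\begin{Defi}
An autocovariance $\gamma$ with spectral measure $\sigma$ \emph{forces Gaussianity} if, in every ergodic system, every real $f\in L^2$ with $\sigma_f\ll\sigma$ is a Gaussian variable, possibly degenerate.
\end{Defi}

In that case every ergodic stationary process with autocovariance $\gamma$ is Gaussian. Indeed, each finite sum $\sum_t b_t(X_t-\E X_t)$ has spectral measure $|\sum_tb_te(t\lambda)|^2\sigma$.

The letter $\cS$ denotes one of the Banach spaces $\ell^r(\Z)$, $1\le r<\infty$, or
\[
c_\beta=\{x:\ (1+|t|)^\beta x(t)\to0\},\qquad \|x\|=\sup_t(1+|t|)^\beta|x(t)|,\qquad\beta\ge0 .
\]
The set $\cC(\cS)$ of autocovariances in $\cS$ is closed, so it is a complete metric space. We call $\cS$ \emph{large} if $r>2$ or $\beta<1/2$, respectively. If $\cS$ is large, there is $\zeta\in(0,1/2)$ such that every sequence of order $O(|t|^{-\zeta})$ belongs to $\cS$ and
\begin{equation}\label{zeta}
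\|x\|_{\cS}\le C\sup_t(1+|t|)^\zeta|x(t)| .
\end{equation}

For $y\in\mathbb C^N$ and $j\in\Z_N=\Z/N\Z$, let
\[
\|y\|_{N,q}=\Big(\frac1N\sum_{t=1}^N|y_t|^q\Big)^{1/q},\qquad \hat y(j)=\frac1N\sum_{t=1}^Ny_te(-tj/N).
\]
Thus $\|y\|_{N,2}^2=\sum_j|\hat y(j)|^2$. For $S\subset\Z_N$, $\cV(S)$ is the space of vectors $y$ such that $\hat y$ vanishes outside $S$. The kernel $F_N(x)=|N^{-1}\sum_{t=1}^Ne(tx)|^2$ satisfies
\begin{equation}\label{fejer}
\int_\T F_N=\frac1N,\qquad\sum_{j\in\Z_N}F_N(x-j/N)=1,\qquad F_N(x)\le(2N|x|)^{-2}.
\end{equation}
Finally, given $f\in L^2$, we denote by $f^{[N]}$ the random vector $(Uf,\ldots,U^Nf)$ and by $c_j(f)$, $j\in\Z_N$, its Fourier coefficients. Then
\begin{equation}\label{pars}
\E|c_j(f)|^2=\int F_N(\lambda-j/N)\,d\sigma_f(\lambda),\qquad
\E[f\bar h]=\sum_{j\in\Z_N}\E\big[c_j(f)\overline{c_j(h)}\big].
\end{equation}

\section{Preliminary results}\label{prelim}

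We first state three known theorems. We then show that a spectral measure with an absolutely continuous part always leaves room for non-Gaussian processes.

\subsection{Random sets of frequencies}

\begin{Theo}[Bourgain (1989)]\label{bourgain}
For each $p\in(2,\infty)$ there is a constant $C_p$ with the following property. Let $N\ge1$, and form $\Lambda$ by retaining each integer of $(0,N/2)$ independently, with probability at most $N^{2/p-1}$. Then, with probability at least $1/2$,
\[
\|y\|_{N,p}\le C_p\|y\|_{N,2}\quad\text{for all }y\in\cV(\Lambda).
\]
\end{Theo}

This is the random form of the main theorem of \cite{Bou}, which holds for every uniformly bounded orthogonal system; see also the exposition \cite{JLOV}. It is proved there for retention probabilities equal to $N^{2/p-1}$. Smaller probabilities are covered by coupling, since the conclusion passes to subsets.

\subsection{Two results on martingales}

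The next two theorems are taken from \cite{BE} and \cite{McL}.

\begin{Theo}[von Bahr and Esseen (1965)]\label{vbe}
If $D_1,\ldots,D_m$ are real martingale differences and $1\le q\le2$, then $\E|\sum_iD_i|^q\le2\sum_i\E|D_i|^q$.
\end{Theo}

\begin{Theo}[McLeish (1974)]\label{mcleish}
For each $n$, let $(\xi_{n,i})_i$ be a finite sequence of real martingale differences. Assume that $\E\max_i\xi_{n,i}^2\to0$ and that $\sum_i\xi_{n,i}^2$ converges in probability to a constant $v>0$. Then $\sum_i\xi_{n,i}$ converges in distribution to $N(0,v)$.
\end{Theo}

\subsection{Non-Gaussian processes with Gaussian marginals}

It is known that a spectral measure which forces Gaussianity must be singular with respect to its translates (see \cite{LPT}). We use the same obstruction, arranged so as to preserve a marginal of given order.

\begin{Prop}\label{negative}
Let $\gamma$ be an autocovariance whose spectral measure $\sigma$ has no atoms and has a nonzero absolutely continuous part. For every $m\ge0$ there is an ergodic, stationary, non-Gaussian process with autocovariance $\gamma$ such that $(X_0,\ldots,X_m)$ is a Gaussian vector.
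\end{Prop}

\begin{proof}
Take disjoint sets $B_1,B_2\subset(0,1/2)$ of positive Lebesgue measure on which the density of the absolutely continuous part is at least $c>0$. By Fubini's theorem there is an irrational $\alpha$ such that $B=B_1\cap(B_2-\alpha)$ has positive measure. Lyapunov's convexity theorem gives $u:B\to\{-1,1\}$ such that
\[
\psi(h):=c\int_Bu(\lambda)e(h\lambda)\,d\lambda=0\quad\text{for }|h|\le m .
\]
Let $Z$ be a circular complex stationary Gaussian process with spectral density $c1_B$, and let $Z'$ be its image under the filter with transfer function $u$. Let $G$ be a centered real stationary Gaussian process whose spectral measure is $\sigma$ minus $c$ times Lebesgue measure on $\pm B\cup\pm(B+\alpha)$. Let $\theta$ be uniform on $\T$, with $Z$, $G$ and $\theta$ independent, and put
\[
X_t=G_t+2\re\big(Z_t+e(\theta+t\alpha)Z'_t\big).
\]
The Gaussian pair $(G,Z)$ is weakly mixing, since its spectral measures have no atoms. Its product with an irrational rotation is therefore ergodic, and so is $\mathbf X$.

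Given $\theta$, the process $\mathbf X$ is centered and Gaussian, with
\[
\E[X_{s+h}X_s\mid\theta]=\gamma(h)+2\re\big(e(\theta+s\alpha)\kappa(h)\big),\qquad\kappa(h)=e(h\alpha)\psi(h)+\psi(-h).
\]
Hence $\mathbf X$ has autocovariance $\gamma$. Since $\kappa(h)=0$ for $|h|\le m$, the conditional law of $(X_0,\ldots,X_m)$ does not depend on $\theta$, so this vector is Gaussian.

The sequence $\kappa$ consists of the Fourier coefficients of a function of modulus $c$ on the disjoint sets $B+\alpha$ and $-B$. Thus $\kappa(h)\ne0$ for some $h$. The conditional variance $v$ of $X_0+X_h$ is then not constant, and $\E(X_0+X_h)^4=3\E v^2>3(\E v)^2$. So $\mathbf X$ is not Gaussian.
\end{proof}

\section{Autocovariances that force Gaussianity}\label{force}

We introduce four conditions on a spectral measure at a finite resolution $1/N$. In Subsection \ref{crit} we prove that they force Gaussianity if they hold at every level of precision. In Subsection \ref{rand} we obtain them by drawing frequencies at random. Throughout, $p\in(2,4]$ and $C_p$ is the constant of Theorem \ref{bourgain}.

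\begin{Defi}\label{scat}
Let $k\ge1$ be an integer. A spectral measure $\sigma$ is \emph{$p$-scattered at level $k$} if there are an integer $N\ge k$, a number $M>0$ and a set $\Lambda$ of integers in $(0,N/2)$ with the following properties.
\begin{description}
\item[H1.] $\sigma(\{\lambda\in[0,1/2]:\ |\lambda-j/N|\ge2/N\text{ for all }j\in\Lambda\})<2^{-k}$.
\item[H2.] $\int F_N(\lambda-j/N)\,d\sigma(\lambda)<2/M$ for every $j\in\Z_N$.
\item[H3.] $\|y\|_{N,p}\le C_p\|y\|_{N,2}$ for every $y\in\cV(\Lambda)$.
\item[H4.] For $a\in(0,1/2)$, let $\Lambda^-=\{j\in\Lambda:j/N\le a\}$, $\Lambda^+=\Lambda\setminus\Lambda^-$ and $S^\pm=\Lambda^\pm+\{-k,\ldots,k\}\subset\Z_N$, and define
\[
\Psi(x)=\Big(\sum_{j\in S^+}\min\big(|\hat x(j)|^2,1/M\big)\Big)^{1/2},\qquad x\in\mathbb C^N .
\]
Whenever $a\in2^{-k}\Z$, $y\in\cV(S^-)$ and $\|y\|_{N,2}\le k$, we have $\Psi(\exp(i\re y))\le1/k$, the exponential being taken coordinatewise.
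\end{description}
\end{Defi}

Conditions H1 and H2 say that $\sigma$ lives near the frequencies $\pm\Lambda/N$, with mass $O(1/M)$ near each one. Condition H4 says that an exponential of the frequencies below $a$ has coefficients of size $M^{-1/2}$ or more at only a few of the frequencies above $a$. Since $\Psi(x)$ is the Euclidean norm of $(\min(|\hat x(j)|,M^{-1/2}))_{j\in S^+}$, we have
\begin{equation}\label{lip}
\Psi(x)\le\|x\|_{N,2},\qquad|\Psi(x)-\Psi(x')|\le\|x-x'\|_{N,2}.
\end{equation}

\subsection{Conditions to force Gaussianity}\label{crit}

In this subsection $\sigma$ has no atoms and is $p$-scattered at every level $k$. The corresponding $N$, $M$ and $\Lambda$ depend on $k$, although the notation does not show it. Let $K_k$ be the set of points of $[0,1/2]$ at distance at most $2/N$ from $\Lambda/N$. By H1, $\sigma([0,1/2]\setminus K_k)<2^{-k}$. We fix an ergodic system and put
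\[
\Hil=\{f\in L^2:\ \sigma_f\ll\sigma\text{ and }\sigma_f\text{ is concentrated on }(0,1/2)\}.
\]
This is a closed complex subspace of centered variables, invariant under every $u(U)$. We first show that its elements have more than two moments.

\begin{Lemm}\label{moment}
There is a constant $A$, depending only on $p$, such that $\|f\|_p\le A\|f\|_2$ for every $f\in\Hil$.
\end{Lemm}

\begin{proof}
The projections of $f$ associated with the sets $\bigcap_{k\ge m}K_k$ converge to $f$ in $L^2$ as $m\to\infty$. By Fatou's lemma, we may therefore assume that $\sigma_f$ is concentrated on $K_k$ for all large $k$. Take such a $k$.

Fix a Schwartz function $\varphi$ on $\R$ with $|\varphi|\ge1$ on $[0,1]$ and with Fourier transform supported in $[-1,1]$. Put $x_t=\varphi(t/N)U^tf$ for $t\in\Z$. Almost surely $\sum_t|x_t|<\infty$, so that
\[
\tilde x(\xi)=\sum_{t\in\Z}x_te(-t\xi)
\]
is continuous on $\T$. For fixed $\xi$ we have $\tilde x(\xi)=u_\xi(U)f$, where $u_\xi(\lambda)=\sum_t\varphi(t/N)e(t(\lambda-\xi))$. By Poisson summation, $u_\xi(\lambda)=0$ if $|\lambda-\xi|>1/N$. Hence $\tilde x(\xi)=0$ almost surely if $\xi$ is at distance more than $3/N$ from $\Lambda/N$. By continuity this holds almost surely for all such $\xi$ at once.

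Let $\Lambda'=\Lambda+\{-3,\ldots,3\}\subset\Z_N$. Fourier inversion gives
\[
x_t=\int_0^{1/N}e(ts)\sum_{j\in\Lambda'}\tilde x(j/N+s)\,e(tj/N)\,ds .
\]
As $\Lambda'$ is a union of seven translates of $\Lambda$, it satisfies H3 with constant $\sqrt7C_p\le3C_p$. Using the Minkowski and Cauchy--Schwarz inequalities and then Parseval's identity, we obtain
\begin{align*}
\|f^{[N]}\|_{N,p}&\le3C_p\int_0^{1/N}\Big(\sum_{j\in\Z_N}|\tilde x(j/N+s)|^2\Big)^{1/2}ds\\
&\le3C_p\Big(\frac1N\int_\T|\tilde x|^2\Big)^{1/2}=3C_p\Big(\frac1N\sum_{t\in\Z}|x_t|^2\Big)^{1/2}.
\end{align*}
Therefore
\[
\E\|f^{[N]}\|_{N,p}^2\le9C_p^2\,\|f\|_2^2\;\frac1N\sum_{t\in\Z}|\varphi(t/N)|^2 .
\]
Let $k\to\infty$. By the ergodic theorem, $\|f^{[N]}\|_{N,p}$ converges almost surely to $\|f\|_p\in[0,\infty]$. Fatou's lemma gives the result with $A=3C_p\|\varphi\|_{L^2(\R)}$.
\end{proof}

For $a\in[0,1/2]$, let $\cF_a$ be the $\sigma$-field generated by all the variables in $\Pi_{(0,a]}\Hil$. The next lemma is the main step.

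\begin{Lemm}\label{mart}
If $a\in(0,1/2)$ is a dyadic rational and $z\in\Pi_{(a,1/2)}\Hil$, then $\E[z\mid\cF_a]=0$.
\end{Lemm}

\begin{proof}
Since $\Pi_{(0,a]}\Hil$ is a complex linear space, the variables $w=\exp(i\re f)$, with $f\in\Pi_{(0,a]}\Hil$, span a dense subspace of $L^2(\cF_a)$. So it suffices to prove that $\E[w\bar z]=0$ for each such $w$. By approximating $z$ with its projections on the sets $\{d\sigma_z/d\sigma\le D\}$, we may assume that $\sigma_z\le D\sigma$ for a constant $D$. We take $k\ge3$ so large that $a\in2^{-k}\Z$, and use the notation of H4. All limits below are as $k\to\infty$.

\emph{Step 1: localization.} Let $B_k=([0,1/2]\setminus K_k)\cup[a-2/N,a+2/N]$. Then $\sigma(B_k)\to0$, and hence $\sigma_f(B_k)\to0$ and $\sigma_z(B_k)\to0$. Each $\lambda\in(0,a]\setminus B_k$ is within $2/N$ of a point of $\Lambda^-/N$. For such $\lambda$, (\ref{fejer}) gives
\[
\sum_{j\notin S^-}F_N(\lambda-j/N)\le2\sum_{l>k}\frac1{4(l-2)^2}\le\frac1{k-2}.
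\]
For any other $\lambda$ the sum is at most $1$. The same argument applies to $(a,1/2)$ and $S^+$. Thus, by (\ref{pars}),
\begin{equation}\label{leak}
\E\sum_{j\notin S^-}|c_j(f)|^2\to0,\qquad\E\sum_{j\notin S^+}|c_j(z)|^2\to0 .
\end{equation}

\emph{Step 2: $w$ has few large coefficients on $S^+$.} Let $y$ be the orthogonal projection of $f^{[N]}$ on $\cV(S^-)$, and put $\Psi_k=\Psi(w^{[N]})$. We have $w^{[N]}=\exp(i\re f^{[N]})$ and $\Psi_k\le1$. Condition H4 holds for all admissible vectors simultaneously, so it applies to the random vector $y$ on the event $\{\|y\|_{N,2}\le k\}$. With (\ref{lip}), this gives
\[
\Psi_k\le\frac1k+\|f^{[N]}-y\|_{N,2}+1_{\{\|y\|_{N,2}>k\}} .
\]
The middle term tends to zero in $L^2$ by (\ref{leak}), and the last event has probability at most $\|f\|_2^2/k^2$. Hence
\begin{equation}\label{psi}
\E\Psi_k^2\to0 .
\end{equation}

\emph{Step 3: the coefficients of $z$ are spread out.} Each $c_j(z)$ belongs to $\Hil$, and $\E|c_j(z)|^2\le2D/M$ by (\ref{pars}) and H2. Applying Lemma \ref{moment} to each of them, we get
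\[
\E\sum_{j\in\Z_N}|c_j(z)|^p\le A^p\sum_{j\in\Z_N}\big(\E|c_j(z)|^2\big)^{p/2}\le A^p(2D/M)^{p/2-1}\|z\|_2^2 .
\]
So the variables $R_k=M^{1/2-1/p}(\sum_j|c_j(z)|^p)^{1/p}$ are bounded in $L^p$, and therefore in $L^2$.

\emph{Step 4: conclusion.} The random set $J=\{j\in S^+:|c_j(w)|^2>1/M\}$ has at most $M\Psi_k^2$ elements. H\"older's inequality gives
\[
\Big(\sum_{j\in J}|c_j(z)|^2\Big)^{1/2}\le|J|^{1/2-1/p}\Big(\sum_j|c_j(z)|^p\Big)^{1/p}\le\Psi_k^{1-2/p}R_k .
\]
Moreover, $\sum_j|c_j(w)|^2=1$ and $\sum_{j\in S^+\setminus J}|c_j(w)|^2\le\Psi_k^2$. We apply the Cauchy--Schwarz inequality separately on $\Z_N\setminus S^+$, on $S^+\setminus J$ and on $J$:
\[
\Big|\sum_jc_j(w)\overline{c_j(z)}\Big|\le\Big(\sum_{j\notin S^+}|c_j(z)|^2\Big)^{1/2}+\Psi_k\|z^{[N]}\|_{N,2}+\Psi_k^{1-2/p}R_k .
\]
The three terms tend to zero in $L^1$, by (\ref{leak}), (\ref{psi}), Step 3 and the identity $\E\|z^{[N]}\|_{N,2}^2=\|z\|_2^2$. By (\ref{pars}), the sum on the left has expectation $\E[w\bar z]$ for every $k$. Thus $\E[w\bar z]=0$.
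\end{proof}

For $n\ge1$, let $\mathcal D_n$ be the partition of $(0,1/2]$ into intervals $I=(a_I,a_I+2^{-n}]$. For $f\in\Hil$, put $f_I=\Pi_If$. By Lemma \ref{mart}, the variables $f_I$, $I\in\mathcal D_n$, ordered from left to right, are martingale differences with sum $f$. Since $\sigma_f$ has no atoms,
\begin{equation}\label{eps}
\epsilon_n:=\sum_{I\in\mathcal D_n}\sigma_f(I)^{p/2}\le\|f\|_2^2\max_{I\in\mathcal D_n}\sigma_f(I)^{p/2-1}\longrightarrow0 .
\end{equation}
Ergodicity now determines the quadratic variation of this martingale.

\begin{Lemm}\label{qv}
For every $f\in\Hil$, as $n\to\infty$,
\[
Q_n(f):=\sum_{I\in\mathcal D_n}|f_I|^2\to\|f\|_2^2\quad\text{and}\quad W_n(f):=\sum_{I\in\mathcal D_n}f_I^2\to0\quad\text{in }L^1 .
\]
\end{Lemm}

\begin{proof}
We first show that the limits exist. Let $n'>n$. For $I\in\mathcal D_n$, with $J$ and $J'$ ranging over the intervals of $\mathcal D_{n'}$ contained in $I$, put
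\[
D_I=|f_I|^2-\sum_J|f_J|^2=2\re\sum_{a_J<a_{J'}}f_J\overline{f_{J'}} .
\]
This variable is $\cF_{a_I+2^{-n}}$-measurable, and $\E[D_I\mid\cF_{a_I}]=0$ by Lemma \ref{mart}. Lemma \ref{moment} gives $\|D_I\|_{p/2}\le2A^2\sigma_f(I)$. By Theorem \ref{vbe} with $q=p/2$,
\[
\E|Q_n(f)-Q_{n'}(f)|^{p/2}\le2(2A^2)^{p/2}\epsilon_n .
\]
So $Q_n(f)$ has a limit $Q(f)$ in $L^1$. The same argument, applied to the real and imaginary parts of $f_I^2-\sum_Jf_J^2$, shows that $W_n(f)$ has a limit $W(f)$ in $L^1$.

For $I\in\mathcal D_n$, the spectral theorem gives
\begin{equation}\label{eig}
\|Uf_I-e(a_I)f_I\|_2\le2\pi2^{-n}\|f_I\|_2 .
\end{equation}
Hence $\|UQ_n(f)-Q_n(f)\|_1\le4\pi2^{-n}\|f\|_2^2$. Thus $Q(f)$ is invariant, and by ergodicity it equals its mean $\|f\|_2^2$.

It remains to prove that $W(f)=0$. For $g,h\in\Hil$ we have $|W_n(g)-W_n(h)|^2\le Q_n(g-h)Q_n(g+h)$. In the limit,
\begin{equation}\label{wlip}
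|W(g)-W(h)|\le\|g-h\|_2\|g+h\|_2\quad\text{almost surely.}
\end{equation}
By definition, $W(f)=\sum_{I\in\mathcal D_n}W(f_I)$, $UW(g)=W(Ug)$, and $W(bg)=b^2W(g)$ for $b\in\mathbb C$. So (\ref{eig}) and (\ref{wlip}) yield, almost surely,
\[
|W(f_I)|\le\sigma_f(I),\qquad|UW(f_I)-e(2a_I)W(f_I)|\le4\pi2^{-n}\sigma_f(I).
\]
Since $U$ preserves scalar products, it follows that, for $I,I'\in\mathcal D_n$,
\[
\big|\E\big[W(f_I)\overline{W(f_{I'})}\big]\big|\le\sigma_f(I)\sigma_f(I')\min\Big(1,\frac{8\pi2^{-n}}{|1-e(2a_I-2a_{I'})|}\Big).
\]
Summing over $I$ and $I'$, we bound $\E|W(f)|^2$ by the integral with respect to $\sigma_f\otimes\sigma_f$ of a function with values in $[0,1]$. As $n\to\infty$, this function tends to zero at every point of $(0,1/2)^2$ outside the diagonal. The diagonal is a null set, so dominated convergence gives $W(f)=0$.
\end{proof}

\begin{Theo}\label{criterion}
Let $p\in(2,4]$. If the spectral measure of $\gamma$ has no atoms and is $p$-scattered at every level, then $\gamma$ forces Gaussianity.
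\end{Theo}

\begin{proof}
Let $Y\neq0$ be a real square integrable variable in an ergodic system, with $\sigma_Y\ll\sigma$. Then $Y=2\re f$, where $f=\Pi_{(0,1/2)}Y\in\Hil$. For each $n$, the variables $\xi_{n,I}=2\re f_I$, $I\in\mathcal D_n$, are martingale differences with sum $Y$. By Lemma \ref{moment} and (\ref{eps}),
\[
\E\max_I|\xi_{n,I}|^p\le(2A)^p\epsilon_n\to0 .
\]
By Lemma \ref{qv},
\[
\sum_I\xi_{n,I}^2=2Q_n(f)+2\re W_n(f)\to2\|f\|_2^2\quad\text{in }L^1 .
\]
Theorem \ref{mcleish} applies. As the sum is $Y$ for every $n$, the variable $Y$ is Gaussian.
\end{proof}

\subsection{Drawing the spectrum at random}\label{rand}

Let $\cS$ be large and let $\zeta<1/2$ be as in (\ref{zeta}). We fix $d$ and $p\in(2,4]$ such that
\[
2\zeta<d<2/p .
\]

\begin{Prop}\label{dense}
For every $k\ge1$, the set $\mathcal O_k$ of autocovariances in $\cC(\cS)$ whose spectral measure is $p$-scattered at level $k$ is open and dense in $\cC(\cS)$.
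\end{Prop}

\begin{proof}
Convergence in $\cC(\cS)$ implies weak convergence of the spectral measures. For fixed $(N,M,\Lambda)$, H1 is a strict upper bound on the measure of a closed set, and H2 consists of finitely many strict bounds on integrals of continuous functions. Conditions H3 and H4 do not involve the measure. So $\mathcal O_k$ is open.

Every $\gamma\in\cC(\cS)$ is the limit in $\cS$ of the autocovariances $(1-|t|/L)_+\gamma(t)$ as $L\to\infty$. It is thus enough to approximate an autocovariance $\gamma_0$ whose spectral density $g$ is an even, nonnegative trigonometric polynomial. Put $G=1+\max g$. The constants below may depend on $g$ and $k$, but not on $N$.

Let $N$ be a large odd integer and let $M=N^d$. For $0<j<N/2$, take independent Bernoulli variables $\delta_j$ with means
\[
\pi_j=g(j/N)M/N\le GN^{d-1},
\]
and let $\Lambda=\{j:\delta_j=1\}$. Let $\gamma_\Lambda$ be the autocovariance with spectral density
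\[
s(\lambda)=\frac NM\sum_{j\in\Lambda\cup(-\Lambda)}\big(1-N|\lambda-j/N|\big)_+ .
\]
We show that, for large $N$, with positive probability $\gamma_\Lambda$ is close to $\gamma_0$ and satisfies H1--H4.

\emph{Approximation.} The function $\E s$ is the piecewise linear interpolant of $g$ at the points $j/N$, with the value at $0$ replaced by zero. So $\E s-g$ has $L^1$ norm $O(1/N)$ and total variation $O(1)$, and
\[
|\E\gamma_\Lambda(t)-\gamma_0(t)|\le CN^{-1}\min(1,N/|t|).
\]
Moreover,
\[
\gamma_\Lambda(t)-\E\gamma_\Lambda(t)=\Big(\frac{\sin(\pi t/N)}{\pi t/N}\Big)^2\frac2M\sum_j(\delta_j-\pi_j)\cos(2\pi tj/N),
\]
where the first factor is $1$ at $t=0$. The last sum is $N$-periodic in $t$, its terms are bounded by $1$, and its variance is at most $GM$. By Bernstein's inequality, with probability tending to one it is at most $M^{1/2}\log N$ in absolute value for every $t$. On this event,
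\[
|\gamma_\Lambda(t)-\gamma_0(t)|\le C\,\frac{\log N}{N^{d/2}}\min\Big(1,\frac N{|t|}\Big)\le C'\,\frac{N^{\zeta-d/2}\log N}{(1+|t|)^{\zeta}}\qquad(t\in\Z).
\]
Since $\zeta<d/2$, (\ref{zeta}) shows that $\|\gamma_\Lambda-\gamma_0\|_\cS\to0$ in probability.

\emph{Conditions H1--H3.} The density $s$ vanishes on the set in H1. Since $s\le N/M$ and $\int F_N=1/N$, H2 holds as well. For large $N$ we have $\pi_j\le N^{2/p-1}$, so H3 holds with probability at least $1/2$ by Theorem \ref{bourgain}.

\emph{Condition H4.} There are finitely many values of $a$ to consider, so it suffices to treat one. As $\E|\Lambda|\le GM/2$, we have $|\Lambda^-|\le GM$ with probability tending to one. We condition on a value of $\Lambda^-$ satisfying this bound. This does not change the distribution of the variables $\delta_j$ with $j/N>a$.

The space $\cV(S^-)$ has real dimension at most $2(2k+1)GM$. By comparison of volumes, its ball of radius $k$ contains a $1/(2k)$-net, for the norm $\|\cdot\|_{N,2}$, with at most
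\[
(1+4k^2)^{2(2k+1)GM}=\exp(C_1M)
\]
points, where $C_1$ does not depend on $N$. Fix a point $y$ of the net, let $x=\exp(i\re y)$, and put
\[
u_j=\sum_{|l|\le k}\min\big(M|\hat x(j+l)|^2,1\big).
\]
Since $\|x\|_{N,2}=1$, we have
\[
0\le u_j\le2k+1,\qquad\sum_ju_j\le(2k+1)M,\qquad M\Psi(x)^2\le\sum_{j/N>a}\delta_ju_j .
\]
Let $\theta=4k^2(C_1+2)$. By convexity, $\exp(\theta u_j)-1\le u_j\exp(\theta(2k+1))/(2k+1)$. Therefore
\begin{align*}
\E\big[\exp(\theta M\Psi(x)^2)\mid\Lambda^-\big]&\le\exp\Big(\sum_{j/N>a}\pi_j\big(\exp(\theta u_j)-1\big)\Big)\\
&\le\exp\big(GN^{d-1}\exp(\theta(2k+1))\,M\big).
\end{align*}
Because $d<1$, this is at most $\exp(M)$ for large $N$. Markov's inequality gives
\[
\Prob\big(\Psi(x)>1/(2k)\mid\Lambda^-\big)\le\exp(-(C_1+1)M).
\]
So, outside an event of conditional probability at most $\exp(-M)$, we have $\Psi(\exp(i\re y))\le1/(2k)$ at every point of the net. The map $y\mapsto\Psi(\exp(i\re y))$ is $1$-Lipschitz by (\ref{lip}), so it is then at most $1/k$ on the whole ball. Hence H4 holds with probability tending to one.

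Given $\epsilon>0$, the event that H1--H4 hold and $\|\gamma_\Lambda-\gamma_0\|_\cS<\epsilon$ thus has probability at least $1/2-o(1)$. This proves that $\mathcal O_k$ is dense.
\end{proof}

We can now prove the main result.

\begin{Theo}\label{main}
\begin{enumerate}
\item Let $\cS=\ell^r$ with $2<r<\infty$, or $\cS=c_\beta$ with $0\le\beta<1/2$. There is a dense $G_\delta$ subset of $\cC(\cS)$ all of whose elements force Gaussianity. In particular, every ergodic stationary process whose autocovariance lies in this subset is Gaussian.
\item Let $\cS=\ell^r$ with $1\le r\le2$, or $\cS=c_\beta$ with $\beta>1/2$. For every nonzero $\gamma\in\cC(\cS)$ and every $m\ge0$, there is an ergodic, stationary, non-Gaussian process with autocovariance $\gamma$ such that $(X_0,\ldots,X_m)$ is Gaussian.
\end{enumerate}
\end{Theo}

\begin{proof}
In the first case, $\bigcap_k\mathcal O_k$ is a dense $G_\delta$ set, by Proposition \ref{dense} and Baire's theorem. Each of its elements tends to zero, so its spectral measure has no atoms, and Theorem \ref{criterion} applies.

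In the second case $\gamma\in\ell^2$. Its spectral measure is then absolutely continuous, and Proposition \ref{negative} applies.
\end{proof}

\section{Some consequences}\label{cons}

\subsection{Prescribing finitely many lags}

The following corollary applies, for example, when $\gamma_0$ is the autocovariance of white noise or of an ARMA process. With white noise and $\cS=c_{0.49}$ it gives the example in the introduction.

\begin{Coro}
Let $\cS$ be large, $0\ne\gamma_0\in\cC(\cS)$, $m\ge0$ and $\epsilon>0$. There is $\gamma\in\cC(\cS)$ which forces Gaussianity, such that $\|\gamma-\gamma_0\|_\cS<\epsilon$ and $\gamma(t)=\gamma_0(t)$ for $|t|\le m$.
\end{Coro}

\begin{proof}
Take $\gamma_n\to\gamma_0$ in $\cC(\cS)$, each $\gamma_n$, $n\ge1$, forcing Gaussianity, and let $\sigma_n$ be the spectral measures. The Gram matrix of the functions $\cos(2\pi t\lambda)$, $0\le t\le m$, in $L^2(\sigma_n)$ converges to their Gram matrix in $L^2(\sigma_0)$. The latter is invertible, because $\sigma_0$ is nonzero and has no atoms. So, for large $n$, there is a linear combination $q_n$ of these cosines with
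\[
\int\cos(2\pi t\lambda)\,q_n(\lambda)\,d\sigma_n(\lambda)=\gamma_0(t),\qquad0\le t\le m,
\]
and its coefficients converge to those of the constant $1$. In particular, $q_n>0$ for large $n$. The autocovariance of $q_n\sigma_n$ forces Gaussianity, since $q_n\sigma_n\ll\sigma_n$. It converges to $\gamma_0$ in $\cS$, since translations are bounded operators on $\cS$.
\end{proof}

\subsection{A test based on the sample autocovariances}

Let $\gamma$ tend to zero and force Gaussianity, and consider the null hypothesis
\[
H_0:\ \mathbf X\text{ is Gaussian, with autocovariance }\gamma\text{ and arbitrary mean.}
\]
Let $\hat\gamma_n(t)$ be the usual sample autocovariances, equal to zero for $t\ge n$, and put
\[
\Delta_n=\sum_{t\ge0}2^{-t}\min\big(1,|\hat\gamma_n(t)-\gamma(t)|\big).
\]
Under $H_0$ the distribution of $\Delta_n$ is completely specified. Given $\alpha\in(0,1)$, let $b_n$ be its quantile of order $1-\alpha$.

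\begin{Coro}
The test which rejects $H_0$ when $\Delta_n>b_n$ has level $\alpha$ for every $n$. Under every ergodic stationary process outside $H_0$, almost surely it rejects for all large $n$.
\end{Coro}

\begin{proof}
The level follows from the definition. The null process is ergodic, so $b_n\to0$. An ergodic alternative with finite variance has an autocovariance different from $\gamma$, because $\gamma$ forces Gaussianity. The ergodic theorem then gives $\liminf\Delta_n>0$ almost surely.

If the variance is infinite, note that clipping the observations to $[-L,L]$ does not increase the sample variance. Applying the ergodic theorem to the clipped process and letting $L\to\infty$, we get $\hat\gamma_n(0)\to\infty$. Again $\liminf\Delta_n>0$ almost surely.
\end{proof}

\subsection{Joint distributions and spectra}

Theorem \ref{main} provides nonzero autocovariances in $\ell^4$ which force Gaussianity. The associated dynamical systems differ markedly from the Gaussian--Kronecker ones, whose spectrum is singular.

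\begin{Coro}
Let $0\neq\gamma\in\cC(\ell^4)$ force Gaussianity, and let $\sigma$ be its spectral measure.
\begin{enumerate}
\item Finitely many jointly stationary and jointly ergodic processes, each with autocovariance $\gamma$, are jointly Gaussian. In particular, they are independent if they are uncorrelated.
\item The Gaussian system with autocovariance $\gamma$ is mixing. Its maximal spectral type on centered functions is the sum of the singular measure $\sigma$ and Lebesgue measure.
\item Every ergodic system containing a function with spectral measure $\sigma$ has this Gaussian system as a factor, and hence has a Lebesgue component in its spectrum.
\end{enumerate}
\end{Coro}

\begin{proof}
For 1, every centered linear combination of the coordinates has a spectral measure which is absolutely continuous with respect to $\sigma$.

For 2, mixing follows from $\gamma(t)\to0$, and $\sigma$ is singular by Proposition \ref{negative}. The maximal spectral type is that of $\sum_{n\ge1}\sigma^{*n}/n!$ (see \cite{CFS}, Chapter 14). For $n\ge2$, $\sigma^{*n}$ has a density, because $\gamma^n\in\ell^2$. The density of $\sigma^{*4}$ is continuous and equals $\sum_t\gamma(t)^4>0$ at the origin. So a sufficiently high convolution power has a density which is positive everywhere.

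For 3, if $\sigma_h=\sigma$, then $Y=2\re\Pi_{(0,1/2)}h$ is real and has spectral measure $\sigma$. The process $(U^tY)_{t\in\Z}$ is therefore Gaussian with autocovariance $\gamma$.
\end{proof}

\section{Discussion}\label{disc}

The objection raised in \cite{CGN} against tests based on a marginal of fixed order holds for every nonzero square summable autocovariance, even when that autocovariance is known. In any larger space $\ell^r$, $r<\infty$, the situation is reversed: for a generic autocovariance, there is no ergodic non-Gaussian alternative to detect.

Ergodicity cannot be dropped, since multiplying a Gaussian process by an independent variable with second moment one preserves its autocovariance. Also, genericity is meant in the topological sense. The spectral measures obtained here are singular, as Proposition \ref{negative} requires, and we have no closed formula for any of them. The theorem therefore does not remove the need for tests of Gaussianity in models with a spectral density.

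On the scale of the spaces $\ell^r$ the answer is complete. On the scale of power decay, only the exponent $\beta=1/2$ is left open. We also do not know whether a single nonzero autocovariance in $\bigcap_{r>2}\ell^r$ can force Gaussianity. Our proof does not reach these cases, because Lemma \ref{moment} needs one exponent $p>2$ at all levels, and this limits the number of selected frequencies to order $N^{2/p}$.

\begin{thebibliography}{99}

\bibitem{BE} B. von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36 (1965), 299--303.

\bibitem{Bou} J. Bourgain. Bounded orthogonal systems and the $\Lambda(p)$-set problem. \emph{Acta Math.} 162 (1989), 227--245.

\bibitem{CFS} I.P. Cornfeld, S.V. Fomin and Ya.G. Sinai. \emph{Ergodic Theory}. Springer, 1982.

\bibitem{CBFM} J.A. Cuesta-Albertos, E. del Barrio, R. Fraiman and C. Matr\'an. The random projection method in goodness of fit for functional data. \emph{Comput. Statist. Data Anal.} 51 (2007), 4814--4831.

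\bibitem{CGN} J.A. Cuesta-Albertos, F. Gamboa and A. Nieto-Reyes. A random-projection based procedure to test if a stationary process is Gaussian. arXiv:0911.3520 (2009).

\bibitem{Epps} T.W. Epps. Testing that a stationary time series is Gaussian. \emph{Ann. Statist.} 15 (1987), 1683--1698.

\bibitem{FS} C. Foia\c{s} and \c{S}. Str\u{a}til\u{a}. Ensembles de Kronecker dans la th\'eorie ergodique. \emph{C. R. Acad. Sci. Paris S\'er. A} 267 (1968), 166--168.

\bibitem{JLOV} H. Jung, B. Langowski, A. Ortiz and T. Vu. Expository article: ``Bounded orthogonal systems and the $\Lambda(p)$-set problem'' by Jean Bourgain. arXiv:2504.18533 (2025).

\bibitem{KL} A. Kanigowski and M. Lema\'nczyk. Spectral theory of dynamical systems. arXiv:2006.11616 (2020).

\bibitem{Kor} T.W. K\"orner. On a theorem of Saeki concerning convolution squares of singular measures. \emph{Bull. Soc. Math. France} 136 (2008), 439--464.

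\bibitem{LW} I. \L aba and H. Wang. Decoupling and near-optimal restriction estimates for Cantor sets. \emph{Int. Math. Res. Not.} (2018), 2944--2966.

\bibitem{LPT} M. Lema\'nczyk, F. Parreau and J.-P. Thouvenot. Gaussian automorphisms whose ergodic self-joinings are Gaussian. \emph{Fund. Math.} 164 (2000), 253--293.

\bibitem{LV} I.N. Lobato and C. Velasco. A simple test of normality for time series. \emph{Econometric Theory} 20 (2004), 671--689.

\bibitem{McL} D.L. McLeish. Dependent central limit theorems and invariance principles. \emph{Ann. Probab.} 2 (1974), 620--628.

\bibitem{Par} F. Parreau. On the Foia\c{s} and Stratila theorem. arXiv:2312.07968 (2023).

\end{thebibliography}

\end{document}
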